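\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\D}{|\nabla|}
\newcommand{\lec}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Gibbs measure for the Zakharov system]{Invariant Gibbs measure for the Zakharov system on the two dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

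\begin{document}

\begin{abstract}
The Zakharov system on a two dimensional torus of any period is solved for almost every initial datum with respect to its Gibbs measure. This measure is $\sigma$-finite, and it is shown to be invariant under the maximal flow. At low temperature, the solutions near the origin exist and remain in equilibrium for an exponentially long time, up to an exponentially small probability. The data lie half a derivative (electric field) and one derivative (ion density) below the optimal deterministic regularity, and the Picard iteration gains no regularity on them. The proof compares Galerkin approximations by a Gronwall argument whose rate is smaller than the logarithm of the cutoff.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Zakharov system \cite{Z}
\begin{equation}\label{Z}
i\p_tu+\Delta u=nu,\qquad \p_t^2n-\Delta n=\Delta(|u|^2)
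\end{equation}
with initial data in thermal equilibrium. The space variable lies in $\T^2_\gamma=(\R/2\pi\gamma_1\Z)\times(\R/2\pi\gamma_2\Z)$, where $\gamma\in\R_+^2$ is arbitrary. The field $u$ is complex, and $n$ is real with mean zero. We give the torus total measure one and write $\Z^2_\gamma$ for the dual lattice. Put
\[
\rho(u):=|u|^2-\int|u|^2,\qquad w:=n+i\D^{-1}\p_tn,\qquad \xi:=w+\rho(u).
\]
The wave equation becomes
\begin{equation}\label{W}
i\p_tw=\D\big(w+\rho(u)\big),
\end{equation}
and the sum of the Hamiltonian and the mass is $\|u\|_{H^1}^2+\frac12\|\xi\|_{L^2}^2-\frac12\|\rho(u)\|_{L^2}^2$.

Fix an inverse temperature $\be>0$. Let $\mu$ be the law of
\[
u_0=\be^{-\frac12}\sum_{k\in\Z^2_\gamma}\frac{g_k}{\LR{k}}e^{ik\cdot x},\qquad
\xi_0=(2/\be)^{\frac12}\sum_{q\in\Z^2_\gamma\setminus\{0\}}g'_qe^{iq\cdot x},
\]
where $g_k,g'_q$ are independent standard complex Gaussians. Let $\pi_N$ be the projection onto $|k|\le N$, and set $\sigma_N:=\E\|\pi_Nu_0\|_{L^2}^2\sim\be^{-1}\log N$. The Gibbs measure is
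\[
d\nu:=e^F\,d\mu,\qquad F:=\lim_{N\to\infty}F_N,\qquad
F_N:=\be\Big(\tfrac12\|\rho(\pi_Nu_0)\|_{L^2}^2-\sigma_N\|\pi_Nu_0\|_{L^2}^2+\tfrac12\sigma_N^2\Big).
\]
It has the same null sets as $\mu$. The corresponding Galerkin system is
\begin{equation}\label{ZN}
\left\{\begin{aligned}
&i\p_tu_N+\Delta u_N=\pi_N(n_Nu_N)+\sigma_Nu_N,&& n_N=\re w_N,\\
&i\p_tw_N=\D\,\xi_N,&& \xi_N=w_N+\rho(u_N),\\
&(u_N,\xi_N)|_{t=0}=(\pi_Nu_0,\xi_0).
\end{aligned}\right.
\end{equation}
The term with $\sigma_N$ only multiplies $u_N$ by $e^{-i\sigma_Nt}$. By conservation of mass, \eqref{ZN} has global solutions.

On the circle, the Gibbs measure with a mass cutoff was constructed by Lebowitz, Rose and Speer \cite{LRS}, and Bourgain \cite{B94} proved its invariance. Kishimoto \cite{K} names the construction of invariant measures in higher dimensions as one reason to study low regularity. He proved local well-posedness on $\T^2_\gamma$ for $(u,n)\in H^{1/2}\times L^2$, and showed that the solution map is not $C^2$ if either exponent is lowered. Global results below the energy space are due to Kishimoto \cite{K2} and Wang \cite{W}. The latter paper also constructs small data in $H^s\times L^2$, $s<\frac12$, whose solutions blow up. Gibbs data belong only to $H^{0-}\times H^{-1-}$, far outside this theory.

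There is also an obstruction on the side of the measure. The focusing quartic measure in two dimensions cannot be normalized, even with a cutoff on the renormalized mass (Brydges and Slade \cite{BS}; Oh, Seong and Tolomeo \cite{OST}, who also treat \eqref{Z}). The closest dynamical result is that of Seong \cite{S}. He weakens the coupling $\Delta(|u|^2)$ to $-\LR{\nabla}^{2\theta}(|u|^2)$ and obtains invariant Gibbs dynamics for $0\le\theta<\frac13$. The Zakharov system is the case $\theta=1$, and to our knowledge no solutions with Gibbs data were known for it.

We prove that these solutions exist and that $\nu$ is invariant as a $\sigma$-finite measure. Fix $0<\e\le\frac1{20}$ and an even $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. For dyadic $K\ge1$ let $S_K:=\chi(\D/K)$, and let $S_{1/2}:=0$. Let $\CC$ be the closure of the trigonometric polynomials in the norm
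\[
\|u\|_{\CC}:=\sup_KK^{-\e}\|S_Ku\|_{L^\infty}.
\]
The phase space is $\mathcal X:=\CC\times H^{-1-\e}$, and $B_R:=\{(u,\xi)\in\mathcal X:\|u\|_\CC\le R\}$. We will see that $\nu(B_R)<\infty$ for every $R$.

\begin{thm}\label{thm1}
Let $\gamma\in\R_+^2$ and $\be>0$. For $\nu$-almost every $z=(u_0,\xi_0)$ there are an open interval $I(z)\ni0$ and a continuous path $\Phi_tz=(u(t),\xi(t))\in\mathcal X$, $t\in I(z)$, with the following properties.

\textup{(i) [Convergence]} On every compact interval $J\subset I(z)$,
\[
\sup_{J}\big(\|u_N-u\|_{\CC}+\|\xi_N-\xi\|_{H^{-1/2}}\big)=O(N^{-c}),\qquad c=c(\e)>0 .
\]
The norm $\|u(t)\|_\CC$ is unbounded near any finite endpoint of $I(z)$.

\textup{(ii) [Equations]} The limit $\rho(u):=\lim_K\rho(S_Ku)$ exists in $C(J;H^{-1/2})$, and $w:=\xi-\rho(u)$ solves \eqref{W} in the sense of distributions. With $n:=\re w$, the solutions of the linear equations
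\begin{equation}\label{lin}
i\p_tv_M+\Delta v_M=\pi_M(nv_M)+\sigma_Mv_M,\qquad v_M(0)=\pi_Mu_0
\end{equation}
converge to $u$ in $C(J;H^{-2\e})$ as $M\to\infty$.

\textup{(iii) [Invariance]} For every $t\in\R$, $\Phi_t$ maps the restriction of $\nu$ to $\{z:t\in I(z)\}$ onto the restriction of $\nu$ to $\{z:-t\in I(z)\}$. If $s,t$ have the same sign, then $\Phi_{s+t}z=\Phi_s\Phi_tz$ for almost every $z$ with $s+t\in I(z)$.
\end{thm}

Although $\nu$ cannot be normalized, it describes a long-lived equilibrium when the temperature is low.

\begin{thm}\label{thm2}
There are $r,c,C,\be_0>0$, depending only on $\gamma$ and $\e$, such that the following holds for $\be\ge\be_0$. Let $\mathbb P:=\nu(\,\cdot\cap B_r)/\nu(B_r)$. For all $T\ge1$,
\[
\mathbb P\big([-T,T]\subset I(z)\text{ and }\Phi_tz\in B_r\text{ for }|t|\le T\big)\ge1-CTe^{-c\be}.
\]
Moreover, $\big|\mathbb P(t\in I(z),\,\Phi_tz\in A)-\mathbb P(A)\big|\le CTe^{-c\be}$ for $|t|\le T$ and every Borel set $A$.
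\end{thm}

Our solutions are unique as the limit of the whole sequence \eqref{ZN}; we do not give a uniqueness class. We also do not decide whether $I(z)=\R$ almost surely. Smooth solutions can blow up \cite{KM}.

Section~\ref{s2} collects counting and probabilistic tools. Section~\ref{s3} contains the main estimates. Theorems~\ref{thm1} and \ref{thm2} are proved in Sections~\ref{s4} and \ref{s5}.

We close this section with an informal description of the proof. A wave frequency $q$ couples the Schr\"odinger frequencies $k'$ and $k=k'+q$ with the phase
\[
\Omega=|k|^2-|k'|^2\mp|q| .
\]
As observed in \cite{K}, resonances $\Omega=O(1)$ occur for every period. For a typical $k$ there are about $O(1)$ of them, and $\widehat n(q)$ has size one. The first Duhamel iterate of $u$ is therefore as large as the data at all frequencies. The problem is critical for the probabilistic scaling of Deng, Nahmod and Yue \cite{DNY}, and we do not attempt an iteration.

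Instead we compare \eqref{ZN} at cutoffs $N$ and $N'\le2N$, using three facts.
\begin{enumerate}
\item The Schr\"odinger flow with a real potential is unitary, so the critical term can be removed exactly. On time intervals shorter than $1/K$, the flow at frequency $K$ is still perturbative.
\item Since the truncated Gibbs measure is invariant, Gaussian estimates are available afresh at every time.
\item The remaining coupling of the two equations, in $L^2\times H^{-1/2}$, is also critical. After averaging in time it is a random matrix of norm $O((\log N)^{7/8})$.
\end{enumerate}
The Gronwall factor is then $N^{o(1)}$, while the change of cutoff produces an error $N^{-c}$.

The second fact is the basis of Bourgain's method \cite{B94,B96}, and of the compactness method in \cite{BTT}. Operator norm bounds for random matrices are used in \cite{DNY,S}. Balancing logarithmic losses against a polynomial rate of convergence goes back to Yudovich, and was used for a static white noise potential by Debussche and Weber \cite{DW}. Our dyadic decompositions in time are versions of the sewing argument of Young \cite{Y} and Gubinelli \cite{G}.

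\section{Settings, Preliminaries}\label{s2}

Implicit constants may depend on $\gamma$, $\e$ and a lower bound for $\be$. The integer $N\ge\be$ is large, and
\[
\al:=(\log N)^{\frac12},\qquad \eta:=\tfrac1{100},\qquad \ell_K:=1+\log K .
\]
We write $A\lea B$ for $A\lec\al^CB$ with an absolute constant $C$. A norm without subscript is the $L^2$ norm or the operator norm on $L^2$. Functions are identified with multiplication operators. We always write $k'=k-q$ with $q\neq0$.

\begin{lem}[Bound of lattice points]\label{count}
Let $K\ge1$, $L>0$, $E\in\R$. Let $\mathcal A$ be the set of pairs $(k,q)$ with $|k|,|q|\lec K$ and $|\Omega-E|\le L$.

\textup{(i)} For fixed $k$, or fixed $k'$, there are $\lec\min\{K^2,K+L\}$ pairs in $\mathcal A$.

\textup{(ii)} For fixed $q$ there are $\lec\min\{K^2,K+KL/|q|\}$ pairs in $\mathcal A$.

\textup{(iii)} If $K^{1/2}\le L\le K$, then $\#\mathcal A\lec K^3(L/K)^{1/3}$.

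\textup{(iv)} If $E=0$ and $L\ge K$, then
\[
\sum_{(k,q)\in\mathcal A,\ \max\{|k|,|k'|\}\sim K}|q|^{\frac12}|\zeta_qf_{k'}g_k|\lec L^{\frac34}\|\zeta\|_{\ell^2}\|f\|_{\ell^2}\|g\|_{\ell^2}.
\]
\end{lem}

\begin{proof}
The number of lattice points in a set is bounded by a constant times the area of its unit neighborhood. In (i) the free frequency lies in an annulus of area $\lec K+L$. In (ii), $k$ lies in a strip of width $L/|q|$, since $\Omega=2k\cdot q-|q|^2\mp|q|$.

(iii) By (ii), the pairs with $|q|\le L$ number $\lec KL^2$. Each other $q$ contributes $\lec K$. Let $P=(K/L)^{1/3}$, and call $q$ exceptional if $|p\cdot q|\le L$ for some lattice point $0<|p|\le P$. There are $\lec P^2KL$ exceptional $q$. If $|q|>L$ is not exceptional, the admissible $k$ are $P$-separated in a strip of width at most one, so there are $\lec K/P$ of them. The total is $\lec KL^2+P^2K^2L+K^3/P$.

(iv) We argue as in \cite{K}. Here $||k|-|k'||\lec\delta:=L/K$, so by orthogonality we may restrict $k,k'$ to an annulus of thickness $O(\delta)$. A circle of radius $\lec K$ meets a strip of width $d$ in arcs of length $\lec(Kd)^{1/2}$. Hence, for fixed $q$, there are $\lec\delta(KL/|q|)^{1/2}\lec L^{3/2}/|q|$ admissible $k$. Apply the Cauchy--Schwarz inequality in $k$ and then in $q$.
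\end{proof}

Summing over translates of the window, we see that sums of $\LR{h\Omega}^{-2}$ obey the bounds (i)--(iii) with $L=1/h$.

We use three standard facts on Gaussian variables.

(P1) If $Y$ is a polynomial of degree $d$ in Gaussians with values in a Hilbert space, then $\|Y\|>x(\E\|Y\|^2)^{1/2}$ with probability $\lec\exp(-cx^{2/d})$. This follows from hypercontractivity \cite{J}.

(P2) Let $A_j$ be matrices of size at most $m$, let $g_j$ be independent real standard Gaussians, and put $s^2=\max\{\|\sum A_jA_j^*\|,\|\sum A_j^*A_j\|\}$. Then $\|\sum g_jA_j\|>xs$ with probability at most $2me^{-x^2/2}$ \cite{T}. For complex Gaussians and weighted shifts $A_j$, the number $s^2$ is the largest row sum or column sum of the variances of the entries.

(P3) If $Y,Y'$ are centered Gaussian vectors and the covariance of $Y$ is at most that of $Y'$, then every seminorm of $Y$ is stochastically dominated by that of $Y'$ \cite{A}.

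A bound holds \emph{with high probability} if, for every $D$, it holds with a constant depending on $D$ outside a set of $\mu$-measure $N^{-D}$. In (P1) and (P2) we take $x\sim\al^d$ and $x\sim\al$. Such bounds extend to suprema over polynomially many indices. They also extend to suprema over our continuous parameters, by a net of polynomial size.

\begin{lem}[The Gibbs measure]\label{gibbs}
We have $F_N\to F$ and $\pi_Nu_0\to u_0$ in $\CC$ almost surely. With high probability, $|F_N-F|+\|\pi_Nu_0-u_0\|_\CC\lec N^{-\e/2}$. For every $R$,
\begin{equation}\label{dens}
\sup_N\big\|e^{F_N}\mathbf 1_{\{\|\pi_Nu_0\|_\CC\le R\}}\big\|_{L^2(\mu)}<\infty .
\end{equation}
There is $R_0\in(0,1]$ such that \eqref{dens} with $R=R_0$ is uniform in $\be\ge R_0^{-2}$. The measure $\nu_N:=e^{F_N}\mu$ makes $(u_N,\xi_N)(t)$ stationary.
\end{lem}

\begin{proof}
For a stationary Gaussian field $f$ of variance $\sigma$, put $Q(f)=\int(|f|^4-4\sigma|f|^2+2\sigma^2)$. Then
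\[
F_N=\tfrac\be2\big(Q(\pi_Nu_0)-m_N^2\big),\qquad m_N:=\|\pi_Nu_0\|^2-\sigma_N .
\]
Let $A,A'$ be finitely supported multipliers with values in $[0,1]$ which agree on $|k|\le K/2$. By Wick's theorem,
\[
\E|Q(Au_0)-Q(A'u_0)|^2\lec\be^{-4}\sum_{k_1-k_2+k_3-k_4=0,\ \max|k_j|>K/2}\ \prod_j\LR{k_j}^{-2}\lec\be^{-4}K^{-1}.
\]
The term $m_N$ is treated in the same way. Thus $\|F_N-F\|_{L^2(\mu)}\lec\be^{-1}N^{-1/2}$ and $\|F_N\|_{L^2(\mu)}\lec\be^{-1}$. The statements on convergence follow from (P1), applied to $F_N-F$ and to the dyadic blocks of $(1-\pi_N)u_0$.

For \eqref{dens} we follow Nelson's argument. Put $\lambda=R^4+\be^{-2}$. On the event in \eqref{dens}, $Q(S_K\pi_Nu_0)\lec\lambda K^{4\e}$. If $x\ge C\be\lambda$, choose $K^{4\e}\sim x/(\be\lambda)$ so that $\be Q(S_K\pi_Nu_0)\le x$. Then $F_N>x$ forces $\be(Q(\pi_Nu_0)-Q(S_K\pi_Nu_0))>x$, which has probability $\lec\exp(-c(\be xK^{1/2})^{1/2})$. For $x\le C\be\lambda$ use the bound $\exp(-c(\be x)^{1/2})$. Since $8\e\le\frac25$, in both cases
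\[
\mu\big(F_N>x,\ \|\pi_Nu_0\|_\CC\le R\big)\lec\exp\Big(-c\lambda^{-\frac12}x\big(1+\tfrac{x}{\be\lambda}\big)^{\frac34}\Big).
\]
This proves \eqref{dens}, uniformly in $\be$ if $\lambda$ is small.

Finally, \eqref{ZN} is a finite dimensional Hamiltonian system for $(u_N,\pi_{2N}w_N)$, and the other modes of $w_N$ rotate. It conserves
\[
\|u_N\|_{H^1}^2+\sigma_N\|u_N\|^2+\tfrac12\|\pi_{2N}\xi_N\|^2-\tfrac12\|\rho(u_N)\|^2 .
\]
The change of variables from $w$ to $\xi$ preserves volume, so Liouville's theorem gives stationarity.
\end{proof}

By Fatou's lemma, $e^F\mathbf 1_{B_R}\in L^2(\mu)$ for all $R$. The next two lemmas are deterministic.

\begin{lem}[Averaging]\label{aver}
Let $T_s$, $s\in\R$, be a continuous family of real-bilinear maps, and put $T^h_s=h^{-1}\int_0^hT_{s+r}\,dr$. Let $Z=(v,g)$ be continuous on $[a,b]$. Then for $h_0>0$,
\[
\Big\|\int_a^b(T_s-T_s^{h_0})(Z(s))\,ds\Big\|\le\sum_{h=h_0/2,\,h_0/4,\dots}\big((b-a)A(h)+hB(h)\big),
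\]
where
\begin{align*}
A(h)&=\sup_{a\le s\le b-h}\|T^h_{s+h}(Z(s+h))-T^h_{s+h}(Z(s))\|,\\
B(h)&=\sup_{a\le s\le b}\big(\|T^h_s(Z(s))\|+\|T^h_{s+h}(Z(s))\|\big).
\end{align*}
\end{lem}

\begin{proof}
We have $T^{2h}_s-T^h_s=\frac12(T^h_{s+h}-T^h_s)$. In the integral of the second term, shift $s$ by $h$. The overlap is bounded by $(b-a)A(h)$ and the two ends by $hB(h)$. Now telescope in $h$.
\end{proof}

\begin{lem}[Gronwall inequality]\label{young}
Let $\kappa\ge1$ and $Z'=G(t)Z+E(t)$ on an interval $J$ with $0\in J\subset[-T,T]$. Suppose that, for $[a,b]\subset J$ with $\kappa(b-a)\le1$,
\[
\Big\|\int_a^bG\Big\|\lec(\kappa(b-a))^{\frac35},\qquad\Big\|\int_a^bE\Big\|\le\delta(b-a)^{\frac35}.
\]
Then $\sup_J\|Z\|\lec e^{C\kappa T}(\|Z(0)\|+\delta)$.
\end{lem}

\begin{proof}
Let $[Z]$ be the H\"older seminorm of order $\frac35$ on an interval $[a,a+\tau]$. Since $\frac35+\frac35>1$, Young's inequality \cite{Y} gives $[Z]\lec\delta+\kappa^{3/5}\|Z(a)\|+(\kappa\tau)^{3/5}[Z]$. Take $\tau=c/\kappa$ and iterate.
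\end{proof}

\section{Linear and trilinear estimates}\label{s3}

\subsection{Estimates at a fixed time}

Two operators appear in the proof. The first is the integrated potential
\[
X^h(f):=\int_0^he^{-ir\Delta}\pi_N\re\big(e^{-ir\D}f\big)\pi_Ne^{ir\Delta}\,dr .
\]
The second acts on a wave $\zeta\in L^2$ and describes the coupling. For dyadic $K$, put
\begin{gather*}
B_K(a,f):=S_K(aS_Kf)-S_{K/2}(aS_{K/2}f),\\
C^{K,h}(f)\zeta:=\frac1h\int_0^he^{-ir\Delta}B_K\big(e^{\mp ir\D}\D^{\frac12}\zeta,\ e^{ir\Delta}f\big)\,dr .
\end{gather*}
The sign is suppressed, and all estimates hold for both signs. The $(k,q)$ entry of $C^{K,h}(f)$ is
\[
|q|^{\frac12}\,b_K(k,k')\,\widehat f(k')\,\frac1h\int_0^he^{ir\Omega}\,dr .
\]
Here $|b_K|\le1$, and $b_K$ is supported in $K/4\le\max\{|k|,|k'|\}\le K$. The last factor is $O(\LR{h\Omega}^{-1})$. If $K$ is large and $\min\{|k|,|k'|\}\le K/16$, then $|\Omega|\sim K^2$. We obtain
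\begin{align}
\|C^{K,h}(f)\|&\lec K^{\frac12}\sup_{0\le r\le h}\|e^{ir\Delta}S_Kf\|_{L^\infty},\label{d1}\\
\|C^{K,h}(f)\|&\lec K^{\frac34(1+\eta)}\|\pi_Kf\|&&\text{if }h\ge K^{-1-\eta},\label{d2}\\
\|C^{K,h}(f)\|&\lec K^{-\frac32}h^{-1}\|\widehat f\|_{\ell^1}&&\text{if }f=\pi_{K/16}f.\label{d3}
\end{align}
For \eqref{d2}, sum Lemma~\ref{count}(iv) over dyadic $L\ge K^{1+\eta}$ with the weight $K^{1+\eta}/L$. Set
\[
p_K(h):=\min\big\{K^{\frac12},\,1+(hK)^{-\frac12}\big\},\qquad h_K:=K^{-1+\eta}.
\]

\begin{prop}\label{fixed}
Let $(u,\xi)=(\pi_Nu_0,\xi_0)$, $W=\re\xi$ and $\rho=\rho(u)$. With high probability the following hold for all $|r|\le1$ and $1\le K\le4N$, with $K$ dyadic where it indexes $S$ or $C$.

\textup{(G1)} For $j=0,1,2$,
\begin{gather*}
\|u\|\lec\al,\qquad\|(S_K-S_{K/2})u\|_{L^\infty}\lec\be^{-\frac12}\al,\qquad\|\pi_K\D^j\xi\|_{L^\infty}\lec\al K^{1+j},\\
\|e^{ir\D}\pi_K\D^j\rho\|_{L^\infty}\lec\al^2\ell_KK^j,\qquad|\widehat\rho(q)|\lec\al^3|q|^{-1},\\
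\|\rho(S_Ku)-\rho(S_{K/2}u)\|_{H^{-1/2}}\lec\al^3K^{-\frac12},\qquad
\|e^{ir\Delta}S_K\pi_N((\rho-\sigma_N)u)\|_{L^\infty}\lec\al^3\ell_K^2 .
\end{gather*}

\textup{(G2)} For $0<h\le\al^{-6}$, $\ \|\pi_{1/h}X^h(\xi)(1+h\D)\|\lec\al h^{\frac12}$.

\textup{(G3)} For integers $M\le M'\le\min\{2M,N\}$, with $h=M^{-3/2}$ and $\Gamma=M^{1-\eta}$,
\begin{gather*}
\Big\|\int_0^he^{-is\Delta}\pi_{M'}(\D\im\xi)\pi_{M'}e^{is\Delta}\,ds\Big\|\lec\al Mh^{\frac12},\\
\big\|\pi_\Gamma\big(W(\pi_{M'}-\pi_M)(-\Delta)^{-1}W-(\sigma_{M'}-\sigma_M)\big)\pi_\Gamma\big\|\lec\al^2M^{-\eta}.
\end{gather*}

\textup{(G4)} For $K,K_1\ge\al^3$, $K_2\le4N$ and $0<h\le1$,
\begin{align*}
&\textup{(a)}\quad\|C^{K,h}(e^{ir\Delta}u)\|\lec\al\ell_Kp_K(h),\\
&\textup{(b)}\quad\|C^{K,h}(e^{ir\Delta}\pi_N(Wu))\|\lec\al^2\ell_KKp_K(h),\\
&\textup{(c)}\quad\Big\|\sum_{K_1\le K\le K_2}C^{K,h_K}(u)\Big\|\lec\al,\\
&\textup{(d)}\quad\|C^{K,h_K}(u)^*u\|\lec\al^2K^{-\eta/6},\\
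&\textup{(e)}\quad\|C^{K,h}(e^{ir\Delta}X^{h'}(\xi)u)\|\lea K^{-\frac1{10}+\eta}\quad\text{if }K\ge\al^7,\ h\ge K^{-1-\eta},\ 0<h'\le K^{-1}.
\end{align*}
\end{prop}

\begin{proof}
(G1) These follow from (P1) and from $\sum_k\LR{k}^{-2}\LR{k-q}^{-2}\lec\LR{q}^{-2}\log(2+|q|)$. For the first bound write $\|u\|^2=\sigma_N+m_N$. For the last one write $(\rho-\sigma_N)u=(|u|^2u-2\sigma_Nu)-m_Nu$. The bracket is a Wick power, whose $k$-th coefficient has variance $\lec\LR{k}^{-2}\log^2(2+|k|)$.

(G2) Split the real part into two complex Gaussian series and use (P2). The $(k,k')$ entry has standard deviation $\lec h\LR{h\Omega}^{-1}(1+h|k'|)$. The entries with $|k'|\le4/h$ have row and column sums $\lec h$ by Lemma~\ref{count}(i). For $|k'|>4/h$ the standard deviation is $\lec h/|k'|$, and the sums are $\lec h^2\al^2\le h$.

(G3) The first bound is proved in the same way; the row and column sums are $\lec M^2h$.

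For the second, put $m=(\pi_{M'}-\pi_M)(-\Delta)^{-1}$ and $Q(Y,Y')=\pi_\Gamma YmY'\pi_\Gamma$. Then $\E Q(W,W)=(\sigma_{M'}-\sigma_M+O(M^{-2}))\pi_\Gamma$. Let $W'$ be an independent copy of $W$, and let $Y,Y'=(W\pm W')/\sqrt2$. These are again independent copies of $W$, and
\[
Q(W,W)-Q(W',W')=Q(Y,Y')+Q(Y',Y).
\]
By Jensen's inequality it suffices to bound the moments of order $\log N$ of $\|Q(Y,Y')\|$.

Condition on $Y$ and put $A=\pi_\Gamma Ym$. For an operator $B\ge0$, the expectation of $Y'BY'$ is at most a constant times the multiplication by the kernel $B(x,x)$. Hence the parameter in (P2) satisfies
\[
s\lec\Gamma\|A\|+\sup_x\|A\delta_x\| .
\]
We have $\|A\|\lec M^{-2}\|\pi_{3M}Y\|_{L^\infty}$, and $A\delta_x$ is Gaussian with $\E\|A\delta_x\|^2\lec\Gamma^2M^{-2}$. So the moments of $s$ of order $\log N$ are $\lec\al\Gamma/M$, as required.

(G4) Let $\omega$ be a complex white noise. By Lemma~\ref{count}(i) and (ii), the row and column sums of $C^{K,h}(\omega)$ are $\lec K^2p_K(h)^2$. Hence
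\begin{equation}\label{wn}
\|C^{K,h}(\omega)\|\lec\al Kp_K(h)\quad\text{with high probability.}
\end{equation}
For $C^{K,h}(e^{ir\Delta}u)$, the entries with $|k'|\ge K/16$ have $O(K^{-2})$ times the variance of those in \eqref{wn}. The other entries add $\lec K\ell_K\LR{hK^2}^{-2}\lec\ell_Kp_K(h)^2$ to each row or column sum. This gives (a).

For (c), note that a pair $(k,k')$ is in the support of $O(1)$ of the $b_K$. The entries with $|k'|<K/16$ contribute $\sum_K\ell_KK^{-1-2\eta}\lec1$. Among the others, a row meets $O(1)$ values of $K$, each with sum $O(1)$. By Lemma~\ref{count}(ii), the column $q$ has sum $\lec\sum_{K\gtrsim|q|}(|q|/K+K^{-\eta})\lec1$.

For (b), condition on $u$. If $f=\pi_Kf$, then (G1) gives
\[
\|\bar uf\|^2=\int\pi_{2K}(|u|^2)\,|f|^2\lec\al^2\ell_K\|f\|^2 .
\]
So the covariance of $\pi_K\pi_N(Wu)$ is $\lec\al^2\ell_K$ times that of $\pi_K\omega$. Apply (P3) and \eqref{wn}.

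For (d), use (P1). The second moment is
\[
\lec K\sum_{k,q}b_K^2\LR{k}^{-2}\LR{k'}^{-2}\LR{h_K\Omega}^{-2}\lec K^{-\eta/3}+\ell_KK^{-1-2\eta},
\]
by Lemma~\ref{count}(iii) with $L=K^{1-\eta}$.

For (e), let $M=K^{9/10}$ and $X=\pi_KX^{h'}(\xi)$. By (G2), $\|X\|\lec\al K^{-1/2}$. We split $Xu$ into three parts.
\begin{itemize}
\item Given $\xi$, the part $X(1-\pi_M)u$ is Gaussian with covariance $\lea K^{-1}M^{-2}$. By (P3) and \eqref{wn} it contributes $\lea K^{-2/5+\eta}$.
\item The Fourier coefficients of $\pi_{4M}X\pi_Mu$ have $\ell^1$ norm $\lea MK^{-1/2}$. By \eqref{d3} this part contributes $\lea K^{-1/10+\eta}$.
\item In $(1-\pi_{4M})X\pi_Mu$ the phase is comparable to $|k|^2$. Its second moment is $\lec\ell_KM^{-2}$, so its norm is $\lea M^{-1}$. By \eqref{d2} it contributes $\lea K^{-3/20+\eta}$.\qedhere
\end{itemize}
\end{proof}

\begin{defn}
A solution of \eqref{ZN} is \emph{$R$-good} on a compact interval $J\ni0$ if, for all $t\in J$, we have $\|u_N(t)\|_\CC\le R$ and the pair $(u_N(t),\xi_N(t))$ satisfies (G1)--(G4). The constant in (G1)--(G4) is fixed in Lemma~\ref{good}.
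\end{defn}

The rest of this section is deterministic. We consider an $R$-good solution on $J\subset[-T,T]$ and drop its subscript $N$. Constants may depend on $R$ and $T$. For $M\le N$ let
\[
V_M(t):=\pi_M(n(t)+\sigma_M)\pi_M,\qquad H_M:=-\Delta+V_M .
\]
Let $U_M(t,s)$ be the unitary propagator of $i\p_t=H_M$ on $\pi_NL^2$. In particular, $u(t)=U_N(t,0)u(0)$.

\subsection{Estimate for the linear flow on short intervals}

\begin{prop}\label{holder}
Let $v(t)=e^{-it\Delta}U_M(t,0)v_0$ with $\|v_0\|\le1$. If $K\ge1$, $0<h\le1/K$ and $t,t+h\in J$, then
\begin{equation}\label{h1}
\|\pi_K(v(t+h)-v(t))\|\lec\al h^{\frac12}+\al^4h .
\end{equation}
If moreover $M=N$ and $h\le\al^{-7}$, then
\begin{equation}\label{h2}
\big\|\pi_K\big(v(t+h)-v(t)+ie^{-it\Delta}X^h(\xi(t))e^{it\Delta}v(t)\big)\big\|\lec\al^4h .
\end{equation}
\end{prop}

\begin{proof}
Let $h\le h_*:=c\al^{-6}$ with $c$ small. For $I=[t,t+h]$ put $X_I=\int_Ie^{-is\Delta}V_M(s)e^{is\Delta}ds$. We first show that
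\begin{equation}\label{h3}
\big\|\pi_{1/h}\big(X_I-e^{-it\Delta}\pi_MX^h(\xi(t))\pi_Me^{it\Delta}\big)(1+h\D)\big\|\lec\al^4h .
\end{equation}
The term $\sigma_M$ contributes $O(\al^2h)$. By \eqref{W}, $w(t+r)=e^{-ir\D}(\xi(t)+y(r))$, where
\[
y(r)=-\rho(t)-i\int_0^re^{ir'\D}\D\rho(t+r')\,dr' .
\]
By (G1), $\|\pi_{5/h}e^{-ir\D}y(r)\|_{L^\infty}\lec\al^4$. This handles the input frequencies $|k'|\le4/h$.

For $|k'|>4/h$ we have $|\Omega|\sim|k'|^2$. By (G1), the supremum and the total variation of $\widehat y(r,\pm q)$ on $[0,h]$ are $\lec\al^3h$. After an integration by parts in $r$, the weighted $(k,k')$ entry is $\lec\al^3h^2/|k'|$. The Hilbert--Schmidt norm of this part is $\lec\al^3h(\log N)^{1/2}$. So \eqref{h3} holds. With (G2) it gives
\begin{equation}\label{h4}
\|\pi_{1/h}X_I(1+h\D)\|\lec\al h^{\frac12}.
\end{equation}

Let $\mathfrak m$ be the supremum of $h^{-1/2}\|(1+h\D)^{-1}(v(t+h)-v(t))\|$ over $h\le h_*$ and $t,t+h\in J$. It is finite, since $v$ is $C^1$. Bisecting $I$ repeatedly in the Riemann sums, we get
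\[
v(t+h)-v(t)+iX_Iv(t)=-i\sum_{j\ge1}\ \sum_{l\text{ odd},\ 0<l<2^j}X_{[t_{j,l},t_{j,l+1}]}\big(v(t_{j,l})-v(t_{j,l-1})\big),
\]
where $t_{j,l}=t+l2^{-j}h$. Apply $\pi_{1/h}$. By \eqref{h4}, each $j$ contributes $\lec\al\mathfrak mh$. We use this for the $O(\al^2)$ values of $j$ with $2^{-j}h\ge N^{-2}$. For the others we use $\|V_M\|\lec\al N$, and they contribute $\lec\al^2h$ in total. Thus
\begin{equation}\label{h5}
\|\pi_{1/h}(v(t+h)-v(t)+iX_Iv(t))\|\lec(\al^3\mathfrak m+\al^2)h .
\end{equation}

It follows that $\|\pi_{1/h}(v(t+h)-v(t))\|\lec\mathfrak m'h^{1/2}$ with $\mathfrak m'=\al+c^{1/2}\mathfrak m$. For $K'>1/h$, we divide $I$ into $O(hK')$ pieces and obtain $\|\pi_{K'}(v(t+h)-v(t))\|\lec\mathfrak m'hK'^{1/2}$. Summation over dyadic $K'$ gives $\mathfrak m\lec\mathfrak m'$. Hence $\mathfrak m\lec\al$ if $c$ is small.

Now \eqref{h2} follows from \eqref{h3} and \eqref{h5}. We also have \eqref{h1} for $h\le h_*$. For larger $h$, divide $I$ into $O(h/h_*)$ pieces.
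\end{proof}

\subsection{Estimate for the change of cutoff}

The renormalization constant is needed in the dynamics only at this point.

\begin{prop}\label{cutoff}
Let $M\le M'\le\min\{2M,N\}$ and $\Gamma=M^{1-\eta}$. For $t\in J$,
\[
\|\pi_{\Gamma/2}(U_{M'}(t,0)-U_M(t,0))\|\lea M^{-\eta}.
\]
\end{prop}

\begin{proof}
\textbf{(I)} We first show that a spectral cutoff at energy $\Gamma^2$ almost commutes with the flow. Let $m\in\{M,M'\}$ and $P_m(t)=\chi(H_m(t)/\Gamma^2)$. Since $\p_tn=\D\im\xi$ and $\p_t^2n=\Delta\re\xi$, (G1) gives $\|\p_t^jV_m\|\lea M^{1+j}$ for $j\le2$.

Write any fixed $\chi_1\in C_c^\infty$ as $\chi_1(x)=\int\check\chi_1(\tau)e^{i\tau x}d\tau$. Duhamel's formula gives
\begin{gather}
\|\chi_1(H_m/\Gamma^2)-\chi_1(-\Delta/\Gamma^2)\|\lea M^{-1+2\eta},\label{c1}\\
\p_tP_m=\frac i{\Gamma^2}\int_\R\int_0^1\tau\check\chi(\tau)\,e^{i\theta\tau H_m/\Gamma^2}(\p_tV_m)e^{i(1-\theta)\tau H_m/\Gamma^2}\,d\theta\,d\tau .\notag
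\end{gather}
In particular $\|\p_tP_m\|\lea M^{2\eta}$. Consider
\[
Z_m(t,s):=P_m(t)U_m(t,s)-U_m(t,s)P_m(s)=\int_s^tU_m(t,r)\,\p_rP_m(r)\,U_m(r,s)\,dr .
\]
Let $h=M^{-3/2}$ and $t=s+h$. In the integrand, replace $U_m$ by the free propagator, $H_m$ by $-\Delta$, and $\p_tV_m(r)$ by $\p_tV_m(s)$. The errors are $\lea M^{-1/2+2\eta}$. By (G3), the remaining integral is $\lea\Gamma^{-2}Mh^{1/2}=hM^{-1/4+2\eta}$. Therefore
\begin{equation}\label{c2}
\|Z_m(t,s)\|\lea
\begin{cases}
hM^{2\eta}&(|t-s|\le h),\\
hM^{-1/4+2\eta}&(|t-s|=h),\\
M^{-1/4+2\eta}&(t,s\in J).
\end{cases}
\end{equation}

\textbf{(II)} Let $\|f_0\|=\|g_0\|=1$ with $g_0=\pi_{\Gamma/2}g_0$. Say $t>0$, and put
\[
f(s)=P_{M'}(s)U_{M'}(s,0)f_0,\qquad g(s)=U_M(s,t)g_0 .
\]
By \eqref{c1} and \eqref{c2}, $g(s)$ differs from each of $P_M(s)g(s)$, $P_{M'}(s)g(s)$ and $\pi_\Gamma g(s)$ by $\lea M^{-1/4+2\eta}$. Up to such an error,
\[
\LR{(U_{M'}(t,0)-U_M(t,0))f_0,g_0}\quad\text{equals}\quad\LR{f(t),g(t)}-\LR{f(0),g(0)} .
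\]

Divide $[0,t]$ into intervals $[s_j,s_{j+1}]$ of length $h$, the last one possibly shorter. On each, differentiate $\LR{U_{M'}(s,s_j)f(s_j),g(s)}$ in $s$. By \eqref{c2}, the jumps at the endpoints add up to $\lea M^{-1/4+2\eta}$. Replacing $U_{M'}(s,s_j)f(s_j)$ by $f(s)$ in the derivative costs $\lea M\cdot hM^{2\eta}$. Since $g=\pi_Mg$, it remains to prove, for each $s$, that
\begin{equation}\label{c3}
|\LR{(V_{M'}-V_M)f,g}|=|\LR{n\Pi f+(\sigma_{M'}-\sigma_M)f,g}|\lea M^{-\eta},
\end{equation}
where $\Pi:=\pi_{M'}-\pi_M$.

\textbf{(III)} Write $H=H_{M'}$ and $V=V_{M'}$. By \eqref{c1} with $\chi_1(x)=x^2\chi(x)$, we have $\|\Pi H^2f\|\lea\Gamma^2M$. We use the identity $\Pi=(-\Delta)^{-1}\Pi(H-V)$ twice. Applied to $Hf$, it gives $\|\Pi Hf\|\lea\Gamma^2/M$. Applied to $f$, it then gives
\[
\|\Pi f+(-\Delta)^{-1}\Pi Vf\|\lea\Gamma^2M^{-3}.
\]
As $\|\pi_Mn\Pi\|\lea M$, we may replace $n\Pi f$ in \eqref{c3} by $-n(-\Delta)^{-1}\Pi Vf$, with an error $\lea M^{-2\eta}$.

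The resulting operator has norm $\lea1$. So we may replace $f$ and $g$ by $\pi_\Gamma f$ and $\pi_\Gamma g$, and then $n=W-\rho$ by $W$. These errors are $\lea M^{-1/4+2\eta}$. The second bound in (G3) now gives \eqref{c3}.
\end{proof}

\subsection{Estimate for the coupling}

Here powers of $\al$ must be counted. We put
\[
\kappa:=\al^{\frac74}=(\log N)^{\frac78}.
\]
Let $\UU(t)$ be a continuous family of contractions on $L^2$ such that $e^{-it\Delta}\UU(t)g_0$ satisfies \eqref{h1} whenever $\|g_0\|\le1$. For dyadic $\Lambda\le4N$, define
\[
G_\pm^{\Lambda}[u](t)\zeta:=\UU(t)^*S_\Lambda\big(e^{\mp it\D}\D^{\frac12}\zeta\cdot S_\Lambda u(t)\big).
\]

\begin{prop}\label{tri}
There is an absolute constant $A$ such that the following holds. If $[a,b]\subset J$ and $\tau:=b-a\le1/\kappa$, then
\begin{equation}\label{t1}
\Big\|\int_a^bG^\Lambda_\pm[u](t)\,dt\Big\|\lec(\kappa\tau)^{\frac35}.
\end{equation}
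If in addition $\Lambda\ge\al^A$, then
\begin{equation}\label{t2}
\Big\|\int_a^be^{it\D}\D^{\frac12}\big(|u|^2-|S_\Lambda u|^2\big)\,dt\Big\|\lea\Lambda^{-\eta/6}\tau^{\frac35}.
\end{equation}
\end{prop}

\begin{proof}
Take unit vectors $\zeta,g_0$, and let $v(t)=e^{-it\Delta}u(t)$ and $g(t)=e^{-it\Delta}\UU(t)g_0$. For \eqref{t1} we have to bound $\sum_{K\le\Lambda}\mathcal I_K$, where
\[
\mathcal I_K=\int_a^bT_s(v(s),g(s))\,ds,\qquad T_s(v,g)=\big\langle B_K(e^{\mp is\D}\D^{\frac12}\zeta,e^{is\Delta}v),\,e^{is\Delta}g\big\rangle .
\]
The averages in Lemma~\ref{aver} are
\[
T^h_s(v,g)=\big\langle C^{K,h}(e^{is\Delta}v)e^{\mp is\D}\zeta,\,e^{is\Delta}g\big\rangle .
\]

Let $K\ge\al^3$. By (G4a), also in the limit $h\to0$,
\begin{equation}\label{t3}
B(h)\lec\al\ell_Kp_K(h),\qquad|\mathcal I_K|\lec\al\ell_KK^{\frac12}\tau .
\end{equation}
We split $A(h)\le A_v(h)+A_g(h)$, according to the factor which carries the increment. By (G4a) and \eqref{h1},
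\begin{equation}\label{t4}
A_g(h)\lec\al\ell_Kp_K(h)\big(\al h^{\frac12}+\al^4h\big)\qquad(h\le1/K).
\end{equation}
We have $i\p_tv=e^{-it\Delta}\pi_N(Wu-(\rho-\sigma_N)u)$. Hence (G4b), \eqref{d1} and (G1) give
\begin{equation}\label{t5}
A_v(h)\lec\ell_K^2\big(\al^2(hK)^{\frac12}+\al^3hK^{\frac12}\big)\qquad(h\le1/K).
\end{equation}

\textbf{(I)} $K\le\al^3$. Since $\|S_Ku\|_{L^\infty}\le RK^\e$, these terms add up to $\lec\al^{3/2+3\e}\tau\le\kappa\tau$.

\textbf{(II)} $\al^3<K\le\al^A$. Here $\ell_K\lec\log\al$. Apply Lemma~\ref{aver} with $h_0=(\al K)^{-1}$. By \eqref{t3}, the averaged integral is $\lec\ell_K\al^{3/2}\tau$, and $\sum hB(h)\lec\ell_K\al^{1/2}K^{-1}$. By \eqref{t4} and \eqref{t5},
\[
\sum_hA(h)\lec\ell_K^2\big(\al^{\frac32}+\al^2K^{-\frac12}+\al^{\frac92}K^{-1}\big)\lec\ell_K^2\al^{\frac32}.
\]
We interpolate the term $\sum hB(h)$ with the second bound in \eqref{t3}. This yields
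\[
|\mathcal I_K|\lec\ell_K^2\al^{\frac32}\tau+\ell_K\al^{\frac45}K^{-\frac1{10}}\tau^{\frac35}.
\]
There are $O(\log\al)$ such $K$, so their sum is $\lec(\kappa\tau)^{3/5}$.

\textbf{(III)} $K>\al^A$, where $A\ge7$. Apply Lemma~\ref{aver} with $h_0=h_K$. By (G4c), the sum over $K$ of the averaged integrals is $\lec\al\tau$. We claim that
\begin{equation}\label{t6}
\sum_hA(h)\lea K^{-\eta/2}.
\end{equation}
For $h\le K^{-1-\eta}$ this follows from \eqref{t4} and \eqref{t5}. For $K^{-1-\eta}<h\le h_K$, divide the increments of $v$ and $g$ into $O(K^\eta)$ steps of length $h'\le1/K$. By \eqref{h1} and (G4a), $A_g(h)\lea K^{-1/2+2\eta}$. By \eqref{h2}, a step of $\pi_Kv$ starting at time $t$ equals
\[
-ie^{-it\Delta}\pi_KX^{h'}(\xi(t))u(t)
\]
plus a remainder of norm $\lea K^{-1}$. We use (G4e) for the first term and \eqref{d2} for the remainder. This gives $A_v(h)\lea K^{-1/10+2\eta}$, and \eqref{t6} follows.

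Also $\sum hB(h)\lea K^{-1+\eta}$. Interpolating as in (II), we find that $\mathcal I_K$ differs from its averaged integral by
\begin{equation}\label{t7}
\lea K^{-\eta/2}\tau+K^{\frac3{10}-\frac25(1-\eta)}\tau^{\frac35}\lec K^{-\eta/2}\tau^{\frac35}.
\end{equation}
The power of $\al$ in \eqref{t7} does not depend on $A$. For large $A$, the sum over $K>\al^A$ is therefore $\lec\tau^{3/5}$. This proves \eqref{t1}.

For \eqref{t2}, take the upper sign and $g=v$. Then $\sum_{K>\Lambda}\mathcal I_K$ is the pairing of $\zeta$ with the integral in \eqref{t2}. The bound \eqref{t7} still holds, as $\|v\|\lec\al$. By (G4d), the averaged integral is $\lea K^{-\eta/6}\tau$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{s4}

We first combine the estimates of Section~\ref{s3}.

\begin{prop}[Difference estimate]\label{diff}
There is $c=c(\e)\in(0,1)$ with the following property. Let $N\le N'\le2N$, with $N$ large depending on $R$ and $T$. Suppose that the solutions of \eqref{ZN} with cutoffs $N,N'$ and the same $(u_0,\xi_0)$ are $R$-good on $J\subset[-T,T]$. Then on $J$,
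\[
\|u_N-u_{N'}\|_\CC+\|w_N-w_{N'}\|_{H^{-1/2}}+\|\rho(u_N)-\rho(u_{N'})\|_{H^{-1/2}}\le N^{-c}.
\]
\end{prop}

\begin{proof}
Denote the two solutions by $(u,w)$ and $(u',w')$. Let $U$ be the propagator with cutoff $N$ and potential $n'=\re w'$, and set $\UU(t)=U(t,0)\pi_N$. By Proposition~\ref{holder}, this family is admissible in Proposition~\ref{tri}. Put
\[
y=\UU(t)u_0,\qquad\phi=y-u,\qquad\psi=w'-w .
\]
Take dyadic numbers $\Lambda\sim N^\eta$ and $\Lambda_\infty\in[2N,4N]$. Proposition~\ref{cutoff}, applied to the second solution, gives
\begin{equation}\label{e1}
\|S_\Lambda(u'-y)\|\lea N^{-\eta}.
\end{equation}

We use the unknowns $f=\UU(t)^*\phi$, $\ b_+=e^{it\D}\D^{-1/2}\psi$ and $b_-=\overline{b_+}$. The equation for $\phi$ is
\[
i\p_t\phi+\Delta\phi=\pi_N(n'\phi)+\sigma_N\phi+\pi_N(u\re\psi).
\]
Hence
\[
i\p_tf=\tfrac12\sum_\pm G^{\Lambda_\infty}_\pm[u]\,b_\pm .
\]
Next, $i\p_tb_+=e^{it\D}\D^{1/2}(|u'|^2-|u|^2)$, and
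\[
|S_\Lambda u'|^2-|S_\Lambda u|^2=\re\Big(\overline{S_\Lambda(u+u')}\,\big(S_\Lambda\phi+S_\Lambda(u'-y)\big)\Big).
\]
With $G_\pm:=G_\pm^\Lambda[u]+G_\pm^\Lambda[u']$, we obtain
\[
i\p_tb_+=\tfrac12\big(G_+^*f+\overline{G_-^*f}\big)+E .
\]
The error $E$ consists of the integrands in \eqref{t2} for $u$ and $u'$, and of the term with $u'-y$. By \eqref{e1}, the last term has norm $\lea\Lambda^{1/2+\e}N^{-\eta}$.

By Proposition~\ref{tri}, Lemma~\ref{young} applies to $Z=(f,b_+)$ with $\delta\lea N^{-\eta^2/6}$. Initially $f=0$. Summing the $H^{-1/2}$ bound in (G1), we have for both solutions
\begin{equation}\label{e2}
\|\rho(u)-\rho(S_Ku)\|_{H^{-1/2}}\lec\al^3K^{-\frac12}.
\end{equation}
With $K\sim N$, this gives $\|b_+(0)\|\lea N^{-1/2}$. Since $e^{C\kappa T}=N^{o(1)}$, we conclude that
\[
\|S_\Lambda(u'-u)\|+\|\psi\|_{H^{-1/2}}\le N^{-c_1},\qquad c_1=\eta^2/7 .
\]

Finally, take $K\sim N^{c_1/4}$. Bernstein's inequality gives $\|S_K(u'-u)\|_{L^\infty}\lec KN^{-c_1}$. By (G1), $\|(1-S_K)u\|_\CC\lec\al K^{-\e}$, and the same holds for $u'$. Together with \eqref{e2}, this proves the remaining bounds.
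\end{proof}

Invariance of $\nu_N$ shows that most solutions are good.

\begin{lem}\label{good}
The constant in \textup{(G1)--(G4)} can be chosen so that the following holds. For all $R$, $T\ge1$ and large $N$, there are sets of data $\mathcal B_N,\mathcal B_N'$ with
\[
\mu(\mathcal B_N)\le N^{-10},\qquad\nu_N(\mathcal B'_N)\lec_RTN^{-10}.
\]
Outside these sets, the solution of \eqref{ZN} is $R$-good on every compact interval $J$, $0\in J\subset[-T,T]$, on which $\|u_N\|_\CC\le R$.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the set where (G1)--(G4) hold with a constant $C_1$. These conditions involve only $(u,\pi_{4N}\xi)$, and they confine it to a ball of radius $N^2$ in $L^2$. Divide each left side by the corresponding right side. On the doubled ball, the Lipschitz constants of these quotients and the vector field of \eqref{ZN} are bounded by a fixed power of $N$. So there is an absolute $D$ such that a solution in $\mathcal G$ satisfies (G1)--(G4) with the constant $2C_1$ for a time $N^{-D}$ in both directions. We use $2C_1$ in the definition of good solutions.

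By Proposition~\ref{fixed}, we can choose $C_1$ so that $\mathcal B_N:=\mathcal G^c$ has $\mu$-measure at most $N^{-2D-20}$. Let $\mathcal B'_N$ be the set of data for which
\[
\big|\{|t|\le T:\ \|u_N(t)\|_\CC\le R,\ (u_N,\xi_N)(t)\notin\mathcal G\}\big|\ge N^{-D}.
\]
Stationarity, Fubini's theorem and \eqref{dens} give $\nu_N(\mathcal B'_N)\lec TN^D\mu(\mathcal G^c)^{1/2}$. Outside the two sets, each $t\in J$ is within $N^{-D}$ of a time at which the solution is in $\mathcal G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We have $\mu(\mathcal B'_N\cap\{\sup_M|F_M|\le\lambda\})\le e^\lambda\nu_N(\mathcal B_N')$, and $\sup_M|F_M|<\infty$ almost surely. By the Borel--Cantelli lemma, almost every $z$ avoids $\mathcal B_N\cup\mathcal B_N'$ for all large $N$, for each pair of integers $R,T$. Fix such a $z$ with $\pi_Nu_0\to u_0$ in $\CC$.

(i) For all $R,T$ there is $N_0$ with the following property.
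\begin{itemize}
\item[$(*)$] Let $0\in J\subset[-T,T]$. If $\sup_J\|u_{N_1}\|_\CC\le R$ for one $N_1\ge N_0$, then $\sup_J\|u_N\|_\CC\le R+1$ for all $N\ge N_0$.
\end{itemize}
Indeed, join $N_1$ to $N$ by a chain in which each step, except perhaps one, doubles or halves the cutoff up to rounding. At each step, Proposition~\ref{diff} applies as long as both norms are at most $R+2$. The errors along the chain add up to $O(N_0^{-c})<1$. So $(*)$ follows by continuity in time.

Let $I(z)$ be the union of the compact intervals $J\ni0$ with $\liminf_N\sup_J\|u_N\|_\CC<\infty$. It contains $0$. It is open, by $(*)$ and the continuity of a single $u_{N_1}$. On a compact $J\subset I(z)$ the solutions are good for all large $N$. By Proposition~\ref{diff}, $u_N$, $w_N$ and $\rho(u_N)$ converge there at the rate $N^{-c}$.

Suppose that $T_+=\sup I(z)<\infty$ and $\|u\|_\CC\le R-1$ on $[0,T_+)$. Then $(*)$ applies on $[0,T']$ for every $T'<T_+$, with the same $N_0$. So $\|u_N\|_\CC\le R+1$ on $[0,T_+]$ for all $N\ge N_0$. This gives $T_+\in I(z)$, a contradiction. The left endpoint is treated in the same way.

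(ii) Given $K$, take $N\sim K^{1/c}$. By \eqref{e2} and (i), $\rho(S_Ku)-\rho(u_N)\to0$ in $C(J;H^{-1/2})$. Hence $\rho(u)=\lim\rho(u_N)$, and we can pass to the limit in the wave equation.

Given $M$, take $N\sim M^{2/c}$. Then $\|\pi_{2M}(n-n_N)\|_{L^\infty}\lec M^{-1/2}$. Let $U_M$ be the propagator built from $n_N$. By unitarity,
\[
\|v_M-U_M(t,0)\pi_Mu_0\|\lea M^{-1/2}.
\]
Apply Proposition~\ref{cutoff} along the cutoffs $M,2M,4M,\dots,N$. This gives $\|\pi_{M^{1/2}}(v_M-u_N)\|\lea M^{-\eta}$. Both functions have $L^2$ norm $\lec\al\sim(\log M)^{1/2}$. Therefore $v_M-u_N\to0$ in $C(J;H^{-2\e})$.

(iii) Let $J$ be a compact interval and $t_0\in J$. Let $\Psi$ be a bounded continuous function on $C(J;\mathcal X)$ which vanishes when $\sup_J\|u\|_\CC>R$. By stationarity,
\[
\int\Psi\big((u_N,\xi_N)(\cdot-t_0)\big)\,e^{F_N}\,d\mu
\]
does not depend on $t_0$. If $J-t_0\subset I(z)$, the integrand converges by (i). Otherwise it vanishes for large $N$, by the definition of $I(z)$. It is uniformly integrable by \eqref{dens}. Passing to the limit, we find:
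\begin{itemize}
\item[$(**)$] The image of $\nu|_{\{J-t_0\subset I(z)\}}$ under $z\mapsto(\Phi_{s-t_0}z)_{s\in J}$ does not depend on $t_0\in J$.
\end{itemize}
For $t>0$, take $J=[0,t]$ and $t_0\in\{0,t\}$, and evaluate the paths at time $t$. This is the invariance.

For $s,t>0$, take $J=[0,s+t]$. When $t_0=t$, almost every path $Z$ satisfies $s\in I(Z(t))$ and $Z(s+t)=\Phi_sZ(t)$. By $(**)$ the same holds when $t_0=0$, which is the flow property. Negative times are symmetric.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{s5}

Take $R_0$ from Lemma~\ref{gibbs}, and let $r=R_0/2$ and $\be\ge R_0^{-2}$. We use the preceding results with $R=R_0$ and $T=1$. All their constants are then independent of $\be$. Also $\|e^F\mathbf 1_{B_r}\|_{L^2(\mu)}\lec1$. As $\be\to\infty$, we have $F\to0$ and $\|u_0\|_\CC\to0$ in probability. Hence $\nu(B_r)\ge\frac12$ for large $\be$.

Let $N_0=\lceil e^{c_0\be}\rceil$, with $c_0>0$ small and $\be$ large. Define
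\[
\mathcal E:=B_r\cap\bigcup_{N\ge N_0}\Big(\mathcal B_N\cup\mathcal B_N'\cup\big\{|F_N-F|+\|\pi_Nu_0-u_0\|_\CC>r/4\big\}\Big).
\]
Where $|F_N-F|\le r/4$ we have $\nu\lec\nu_N$, which controls the contribution of $\mathcal B'_N$. For the other two sets we use the Cauchy--Schwarz inequality. By Lemmas~\ref{gibbs} and \ref{good},
\[
\nu(\mathcal E)\lec N_0^{-1}\le e^{-c_0\be}.
\]

Let $z\in B_r\setminus\mathcal E$. Then $\|u_N(0)\|_\CC<R_0$ for all $N\ge N_0$. For $|t|\le1$, as long as $\|u_{N_0}\|_\CC\le R_0$, this solution is good. By (G1),
\[
\|u_{N_0}(t)\|_\CC\lec\be^{-\frac12}(\log N_0)^{\frac12}\lec c_0^{\frac12}.
\]
We fix $c_0$ so that the left side is at most $r/2$. By continuity, this bound holds on $[-1,1]$. Proposition~\ref{diff} and the argument for $(*)$ then give
\[
\sup_{|t|\le1}\|u_N(t)\|_\CC\le r/2+CN_0^{-c}\le r\qquad(N\ge N_0).
\]
Thus $[-1,1]\subset I(z)$, and $\Phi_tz\in B_r$ for $|t|\le1$.

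We now iterate. Let $z\in B_r$, and suppose that its solution exists and stays in $B_r$ up to an integer time $j\ge0$, with $\Phi_jz\notin\mathcal E$. By the flow property at rational times, almost every such solution stays in $B_r$ on $[j,j+1]\cap I(z)$. By Theorem~\ref{thm1}(i), it then exists up to time $j+1$. The same holds for negative times.

So, up to a null set, the event in Theorem~\ref{thm2} can fail only if $j\in I(z)$ and $\Phi_jz\in\mathcal E$ for some integer $|j|\le T$. By invariance, these data have $\nu$-measure at most $(2T+1)\nu(\mathcal E)$. This proves the first assertion.

For the second, let $D_\pm$ be the set of data whose solutions exist and stay in $B_r$ between the times $0$ and $\pm t$. By $(**)$, $\Phi_t$ maps $\nu|_{D_+}$ onto $\nu|_{D_-}$. The difference to be estimated is therefore at most $\mathbb P(B_r\setminus D_+)+\mathbb P(B_r\setminus D_-)$, and the first assertion applies. \qed

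\end{document}
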